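\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm,mathrsfs}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}
\numberwithin{equation}{section}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\calA}{\mathcal A}
\newcommand{\calB}{\mathcal B}
\newcommand{\calM}{\mathcal M}
\newcommand{\scrF}{\mathscr F}
\newcommand{\scrG}{\mathscr G}
\newcommand{\scrV}{\mathscr V}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\leg}[2]{\genfrac{(}{)}{}{}{#1}{#2}}
\DeclareMathOperator{\rank}{rank}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title{Elliptic curves of every rank up to seven over every number field}
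\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every number field has infinitely many elliptic curves of rank exactly $r$ for each $0\le r\le 7$. Zywina had proved this for $r\le 4$. The new curves are fibers of elliptic K3 surfaces over $\QQ$ whose singular fibers all lie over rational points. A theorem of Kai controls the bad primes of the fibers, and the primes at which the surfaces themselves degenerate make a $2$-descent sharp. We also obtain rank $8$ over almost all quadratic fields, and over all number fields if Tate--Shafarevich groups are finite.
\end{abstract}

\maketitle

\section{Introduction}

Fix a number field $K$. By the Mordell--Weil theorem, every elliptic curve over $K$ has finite rank. There are many constructions of infinite families of curves of rank at least $r$, but it is much harder to show that infinitely many curves have rank exactly $r$. Let us say that rank $r$ \emph{occurs infinitely often over $K$} if the elliptic curves over $K$ of rank $r$ have infinitely many $j$-invariants. Zywina \cite{Z26} proved that the ranks $0,\dots,4$ occur infinitely often over every $K$. We extend this range.

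\begin{thm}\label{T:main}
Each rank $0\le r\le 7$ occurs infinitely often over every number field $K$. For $r\in\{5,6,7\}$, this remains true among the curves with $\Sha(E/K)[2]=0$.
\end{thm}

For the next rank we have two partial results.

\begin{thm}\label{T:eight}
\hfill
\begin{enumerate}
\item[(i)] There is a constant $\omega_0$ such that rank $8$ occurs infinitely often over every quadratic field in which at least $\omega_0$ primes ramify.
\item[(ii)] Over every number field $K$ there are elliptic curves, with infinitely many $j$-invariants, whose $2^\infty$-Selmer group has corank $8$. Hence rank $8$ occurs infinitely often over $K$ if $\Sha(E/K)[2^\infty]$ is finite for all $E/K$.
\end{enumerate}
\end{thm}

The fields in (i) have density $1$ among quadratic fields ordered by discriminant. Part (i) uses the $2$-converse theorem of the recent preprint \cite{OAI}; nothing else in the paper depends on that preprint.

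The heuristic of \cite{PPVW} predicts that every rank up to $20$ occurs infinitely often over $\QQ$. We fall well short of this, and we do not prove unconditionally that rank $8$ occurs infinitely often over $\QQ$. Our method would need an elliptic surface over $\QQ$ of rank $8$ with a $2$-torsion section and with all singular fibers over rational points. We do not know one.

\subsection{Earlier results}

Over a general number field, rank $0$ is due to Mazur and Rubin \cite{MR}, and rank $1$ to Koymans and Pagano \cite{KP} and independently to Zywina \cite{Z25b}. Zywina treated rank $2$ over $\QQ$ in \cite{Z25a}, and then all $r\le 4$ over all $K$ in \cite{Z26}. Savoie \cite{Sav} has found infinitely many curves over $\QQ(i)$ of ranks $4$ and $6$, all with $j$-invariant $1728$. Achenjang and Woo \cite{AW} have found a curve over $\QQ$ with infinitely many quadratic twists of rank $2$. Lower bounds go much further: Elkies \cite{Elk} gives infinitely many curves over $\QQ$ of rank at least $19$.

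We take from \cite{Z26} the combination of descent by $2$-isogeny with Kai's theorem \cite{Kai}, and also the two auxiliary primes of \S\ref{SS:primes}. Shrinking a Selmer group one prime at a time is a technique from \cite{CSS} and \cite{MR}. Our surfaces are related to Fermigier's construction \cite{Fer}, which follows Mestre and uses several representations of a number as a sum of two squares. Combining quadratic twists over a cover of genus $0$ is as in Rubin and Silverberg \cite{RS}.

\subsection{Overview}

Section~\ref{S:ideas} explains the strategy informally, and \S\ref{S:background} collects facts about descent. A general criterion is stated in \S\ref{S:general} and proved in \S\ref{S:proof}. We apply it to three surfaces in \S\ref{S:main} to obtain Theorem~\ref{T:main}. Theorem~\ref{T:eight} is proved in \S\ref{S:eight}.

\subsection{Notation}

We identify a finite place $v$ of $K$ with its prime ideal and with its normalized valuation. The completion is $K_v$, its valuation ring is $\OO_v$, and $(\,,\,)_v$ is the quadratic Hilbert symbol. If $S$ is a finite set of places containing the infinite ones, $\OO_S$ denotes the ring of $S$-integers. We use the same symbol for a nonzero element of a field and for its square class. All dimensions are over $\FF_2$.

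\section{Ideas and motivation}\label{S:ideas}

Consider a curve $E\colon y^2=x^3+ax^2+bx$ over $K(T)$ whose singular fibers lie over $K$-rational points. Kai's theorem provides $t\in K$ for which each singular fiber contributes just one new bad prime to $E_t$. A descent by $2$-isogeny can then be arranged to give
\[
\rank E_t(K)\le \deg\mathcal N-4,
\]
where $\mathcal N$ is the conductor of $E$. The surfaces in \cite{Z26} have generic rank equal to this bound, which forces their geometric genus to be $0$. Our surfaces are K3 surfaces, so the bound is too large. For the surface of rank $7$ it is $12$.

The surplus comes from square classes $f(t)$, where $f$ is a factor of $b$ or of $a^2-4b$ that does not arise from a section. When $K$ is large, such a class can pass the local tests at all primes where the surface has good reduction. We therefore use the primes where it does not. Suppose that the roots of $b$ form two $v$-adic clusters. As $t$ moves one step from the first cluster towards the second, the parity of $v(f(t))$ changes exactly when $f$ has an odd number of roots in each cluster. So $v$ can be used to impose a linear condition on $f$. Such a step is available over every finite extension of $\QQ_p$, and this is why one surface over $\QQ$ serves for all $K$.

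We also need surfaces of large rank whose singular fibers lie over rational points. Three representations of a number as a sum of two squares give one of rank $6$. A seventh section comes from the identities
\begin{equation}\label{E:numbers}
\begin{gathered}
91205=266^2+143^2=182^2+241^2=209^2+218^2=182^2+209^2+120^2,\\
266\cdot143=182\cdot209.
\end{gathered}
\end{equation}
They reflect the fact that $182$, $209$, their sum and their difference are all legs of integral right triangles with other leg $120$. We believe that this example goes back to Leech \cite{Lee}. The resulting surface degenerates at $11$, $13$, $17$, $19$ and $23$, and these five primes lower the bound from $12$ to $7$.

\section{Background on descent}\label{S:background}

\subsection{$2$-descent}

A reference is \cite[\S X.4]{Sil}. Let $F$ be a field of characteristic $0$ and let $a,b\in F$. Put $a':=-2a$ and $b':=a^2-4b$, and assume $bb'\ne0$. The curves
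\[
E\colon y^2=x^3+ax^2+bx\qquad\text{and}\qquad E'\colon y^2=x^3+a'x^2+b'x
\]
are related by dual isogenies $\phi\colon E\to E'$ and $\hat\phi\colon E'\to E$ of degree $2$. There is a homomorphism $E(F)\to F^\times/F^{\times2}$ with kernel $\hat\phi(E'(F))$ that sends $(0,0)$ to $b$ and every other affine point $(x,y)$ to $x$. Let $W(E/F)$ be its image, and let $W'(E/F)$ be the image of the corresponding map on $E'(F)$. If $E(F)$ is finitely generated, then by \cite[Lemma~3.1]{Z26}
\begin{equation}\label{E:rank}
\rank E(F)=\dim W(E/F)+\dim W'(E/F)-2.
\end{equation}

Replacing $(a,b)$ by $(\lambda^2a,\lambda^4b)$ with $\lambda\in F^\times$ changes neither group. Since $(a'',b'')=(4a,16b)$, every statement below has a \emph{dual}, in which primed and unprimed objects are exchanged.

\subsection{Number field case}

Let $E$ be defined over $K$, and write $W_v=W_v(E):=W(E/K_v)$ and $W'_v=W'_v(E):=W'(E/K_v)$. The Selmer group $V(E)$ consists of the classes in $K^\times/K^{\times2}$ that lie in $W_v$ for all $v$. Define $V'(E)$ dually, and put
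\[
\sigma(E):=\dim V(E)+\dim V'(E)-2.
\]
Local duality and a theorem of Cassels \cite{Cas} give
\begin{equation}\label{E:duality}
|W_v|\cdot|W'_v|=|K_v^\times/K_v^{\times2}|
\end{equation}
and
\begin{equation}\label{E:Cassels}
|V(E)|/|V'(E)|=\prod_v\tfrac12|W_v|;
\end{equation}
see also \cite[Lemma~3.2]{Z26}. Formula \eqref{E:duality} holds for any such curve over $K_v$. Let $r_2(E)$ be the corank of the $2^\infty$-Selmer group, that is, $\rank E(K)$ plus the corank of $\Sha(E/K)[2^\infty]$. The next lemma is standard.

\begin{lemma}\label{L:sigma}
We have $\rank E(K)\le r_2(E)\le\sigma(E)$ and $r_2(E)\equiv\sigma(E)\pmod 2$. If $\rank E(K)=\sigma(E)$, then $\Sha(E/K)[2]=0$.
\end{lemma}
\begin{proof}
By \eqref{E:rank} and the descent sequences,
\[
\sigma(E)=\rank E(K)+\dim\Sha(E/K)[\phi]+\dim\Sha(E'/K)[\hat\phi].
\]
This gives the last assertion, since $\hat\phi\phi=2$. Let $G$ and $G'$ be the maximal divisible subgroups of $\Sha(E/K)[2^\infty]$ and $\Sha(E'/K)[2^\infty]$, and let $H$ and $H'$ be the finite quotients. The isogenies map $G$ and $G'$ onto each other, so $\dim G[\phi]+\dim G'[\hat\phi]=\dim G[2]$ and
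\[
\sigma(E)=r_2(E)+\dim H[\phi]+\dim H'[\hat\phi].
\]
The Cassels--Tate pairings on $H$ and $H'$ are alternating and nondegenerate, and $\phi$ is adjoint to $\hat\phi$. Hence $|H[\phi]|/|H'[\hat\phi]|=|H[\phi]|/|H'/\phi H|=|H|/|H'|$ is a square.
\end{proof}

\subsection{Some local computations}

\begin{lemma}\label{L:local}
Let $v\nmid6$ be a finite place and let $a,b\in\OO_v$ with $bb'\neq 0$. Let $N_v\subseteq K_v^\times/K_v^{\times2}$ be the group of classes of even valuation.
\begin{enumerate}
\item[(i)] If $v(b)=0$, then $W_v\subseteq N_v$. If $v(bb')=0$, then $W_v=W'_v=N_v$.
\item[(ii)] If $v(a)>0$ and $v(b)=1$, then $W_v=\{1,b\}$ and $W'_v=\{1,b'\}$.
\item[(iii)] Let $v(a)=0$ and $v(b)>0$. If $v(b)$ is odd or $a$ is a square in $K_v$, then $W_v=K_v^\times/K_v^{\times2}$ and $W'_v=1$. Otherwise $W_v=W'_v=N_v$.
\end{enumerate}
\end{lemma}
\begin{proof}
Here \eqref{E:duality} reads $|W_v|\cdot|W'_v|=4$. Put $P(x):=x^3+ax^2+bx$.

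(i) If $v(x)$ is odd, then $v(P(x))$ equals $v(x)$ or $3v(x)$, so $P(x)$ is not a square. The second claim follows from the first, its dual and \eqref{E:duality}.

(ii) The classes $b\in W_v$ and $b'\in W'_v$ have valuation $1$. Apply \eqref{E:duality}.

(iii) Suppose that $v(b)$ is odd. Let $\chi$ be the quadratic character of the residue field, which has $q\ge5$ elements. Since $\sum_z\chi(z^2-a)=-1$, at least $(q-1)/2\ge2$ terms equal $-1$. So there is a unit $z$ for which $x:=z^2-a$ is a nonsquare unit. Then $P(x)\equiv x^2z^2\pmod v$, so $x\in W_v$. The classes $x$ and $b$ generate $K_v^\times/K_v^{\times2}$.

Suppose that $v(b)$ is even, and let $v(x)$ be odd. If $0<v(x)<v(b)$, then $P(x)$ lies in the square class of $a$. Otherwise $v(P(x))$ is odd. So $W_v$ contains every uniformizer if $a$ is a square, and $W_v\subseteq N_v$ if not. Also $W'_v\subseteq N_v$ by the dual of (i). In each case \eqref{E:duality} finishes the proof.
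\end{proof}

\begin{lemma}\label{L:constant}
For every place $v$, the groups $W_v$ and $W'_v$ are locally constant functions of $(a,b)\in K_v^2$ on the set where $bb'\ne0$.
\end{lemma}
\begin{proof}
Under a small change of $(a,b)$, the class of $b$ is unchanged, a nonzero square value of $x^3+ax^2+bx$ remains a square, and a nonzero root in $K_v$ moves within its square class. So $W_v$ and $W'_v$ can only grow, and \eqref{E:duality} shows that they do not.
\end{proof}

\section{General theorem}\label{S:general}

Let $a,b\in K[X,Y]$ be forms of degrees $2N$ and $4N$ with $bb'\ne0$. They define an elliptic curve $E$ over $K(T)$, where $T=X/Y$. Let $\calB\subset\PP^1$ be the set of zeros of $bb'$. There is a fiber $E_t$ over each point $t\notin\calB$. We write $\calB=\calA\sqcup\calM\sqcup\calM'$, where $\calA$ is the set of common zeros of $b$ and $b'$, the set $\calM$ consists of the other zeros of $b$, and $\calM'$ consists of the other zeros of $b'$. We assume the following.
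\begin{enumerate}
\item[(a)] $\calB\subseteq\PP^1(K)$.
\item[(b)] Neither $\calM$ nor $\calM'$ is empty.
\item[(c)] Each point of $\calA$ is a simple zero of $b$, and hence also of $b'$.
\item[(d)] At each $e\in\calM$, either $b$ vanishes to odd order or $a(e)$ is a square in $K$. At each $e\in\calM'$, either $b'$ vanishes to odd order or $a'(e)$ is a square in $K$.
\end{enumerate}

Let $\scrF$ be the vector space of subsets of $\calA\cup\calM$ of even cardinality, under symmetric difference. For $I\in\scrF$, let $f_I\in K[X,Y]$ be a form of degree $|I|$ with zero set $I$. Its degree is even, so it has a well-defined square class $f_I(t)$ at each $t\in\PP^1(K_v)-\calB$.

We say that a finite place $v$ \emph{detects} a subset $J\subseteq\calA\cup\calM$ if there are $t_0,t_1\in\PP^1(K_v)-\calB$ such that all classes in $W_v(E_{t_0})$ and $W_v(E_{t_1})$ have even valuation and
\[
v(f_I(t_0))+v(f_I(t_1))\equiv|I\cap J|\pmod2\qquad\text{for all }I\in\scrF.
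\]
This does not depend on the coordinates or on the scaling of $f_I$. Subsets $J_1,\dots,J_k$ are \emph{independent} if the functionals $I\mapsto|I\cap J_i|\bmod 2$ on $\scrF$ are linearly independent. Equivalently, no nonempty subfamily has symmetric difference $\emptyset$ or $\calA\cup\calM$. We define $\scrF'$, $f'_I$, and detection and independence for subsets of $\calA\cup\calM'$ dually, using $W'_v$.

Fix integers $k,k'\ge0$ and put
\[
r:=2|\calA|+|\calM|+|\calM'|-4-k-k'.
\]
Our last two assumptions are these.
\begin{enumerate}
\item[(e)] There are $k+k'$ distinct finite places $v_1,\dots,v_k,v'_1,\dots,v'_{k'}$ such that the $v_i$ detect $k$ independent subsets of $\calA\cup\calM$, one each, and the $v'_i$ detect $k'$ independent subsets of $\calA\cup\calM'$, one each.
\item[(f)] $\rank E(K(T))\ge r$.
\end{enumerate}

\begin{thm}\label{T:general}
Assume \textup{(a)--(f)}.
\begin{enumerate}
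\item[(i)] For infinitely many $t\in\PP^1(K)-\calB$, we have $\rank E_t(K)=r$ and $\Sha(E_t/K)[2]=0$.
\item[(ii)] For infinitely many $t\in\PP^1(K)-\calB$, we have $r_2(E_t)=r+1$.
\end{enumerate}
In both cases the curves $E_t$ have infinitely many $j$-invariants.
\end{thm}

Part (i) with $k=k'=0$ is essentially the case of \cite[Theorem~4.1]{Z26} in which all additive fibers have type III.

\section{Proof of Theorem~\ref{T:general}}\label{S:proof}

After a linear change of variables we may assume that $\calB\subseteq\OO_K$. We write $a(T)$ for $a(T,1)$, and likewise for other forms. Fix $e_0\in\calM$ and $e'_0\in\calM'$, and normalize
\[
f_I(T)=\prod_{e\in I}\frac{T-e}{e'_0-e}\quad(I\in\scrF),\qquad
f'_I(T)=\prod_{e\in I}\frac{T-e}{e_0-e}\quad(I\in\scrF').
\]
Then $I\mapsto f_I$ is a homomorphism modulo squares, and $f_I(e'_0)=1$.

The $j$-invariant of $E$ has a pole at $e_0$, so it is nonconstant and takes each value finitely often. By Silverman's specialization theorem \cite{Sil83} and (f), there is a finite set $D\subseteq K$ containing $\calB$ such that
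\begin{equation}\label{E:lower}
\rank E_t(K)\ge r\qquad\text{for all }t\in K-D.
\end{equation}
Since $D$ may be enlarged at will, it suffices to find one $t\in K-D$ for each part of the theorem.

\subsection{Choice of primes}\label{SS:primes}

\begin{lemma}\label{L:cut}
There are points $t_{v_i}\in\PP^1(K_{v_i})-\calB$, for $1\le i\le k$, such that all classes in $W_{v_i}(E_{t_{v_i}})$ have even valuation and
\[
\scrG:=\{I\in\scrF: v_i(f_I(t_{v_i}))\text{ is even for all }i\}
\]
has dimension $|\calA|+|\calM|-1-k$.
\end{lemma}
\begin{proof}
The two points $t_0,t_1$ attached to $v_i$ give functionals $\lambda_{i,j}(I):=v_i(f_I(t_j))\bmod2$ on $\scrF$. By (e), the product $\bigwedge_i(\lambda_{i,0}+\lambda_{i,1})$ is nonzero. So some term $\bigwedge_i\lambda_{i,j_i}$ of its expansion is nonzero. Take $t_{v_i}=t_{j_i}$.
\end{proof}

Fix such points, and dually fix points $t_{v'_i}$ and a subspace $\scrG'\subseteq\scrF'$. Let $S$ be a finite set of places that contains the infinite places, the places dividing $6$, and all $v_i$ and $v'_i$. Take $S$ so large that
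\begin{itemize}
\item $\OO_S$ is a principal ideal domain containing the coefficients of $a$ and $b$;
\item the leading coefficients of $b(T)$ and $b'(T)$, and the differences of distinct elements of $\calB$, lie in $\OO_S^\times$.
\end{itemize}
Then $a(e)\in\OO_S^\times$ for $e\in\calM\c\calM'$, since $a^2=b'+4b$. At the remaining $v\in S$ choose $t_v\in\PP^1(K_v)-\calB$ arbitrarily. By Lemma~\ref{L:constant}, each $t_v$ has an open neighborhood $U_v\subseteq\PP^1(K_v)-\calB$ on which $W_v(E_t)$, $W'_v(E_t)$ and the classes of all $f_I(t)$ and $f'_I(t)$ are constant.

Every ray class contains infinitely many prime ideals. So there is a prime $\q=\pi\OO_K$ outside $S$ such that $\pi$ is a square at every place of $S$; see \cite[Lemma~5.7]{Z26}. Likewise there is a prime $\q'=\pi'\OO_K$ outside $S\cup\{\q\}$ such that $\pi'$ is a square at every place of $S\cup\{\q\}$. Hilbert reciprocity shows that $\pi$ is a square at $\q'$, and that every element of $\OO_S^\times$ is a square at both $\q$ and $\q'$. Thus $\pi$ and $\pi'$ play dual roles.

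\subsection{A choice of elliptic curve}\label{SS:curve}

Our analytic input is the following.

\begin{prop}[Kai]\label{P:Kai}
Let $\Sigma\supseteq S$ be a finite set of places, and let $x_v\in K_v^2-\{0\}$ be given for each $v\in\Sigma$. There is a pair $x=(m,n)\in\OO_\Sigma^2$ such that
\begin{itemize}
\item the elements $m-en$, for $e\in\calB$, generate distinct nonzero prime ideals of $\OO_\Sigma$;
\item at each finite $v\in\Sigma$, the pair $x$ is as close to $x_v$ as we wish;
\item at each infinite $v$, a positive real multiple of $x$ is as close to $x_v$ as we wish.
\end{itemize}
\end{prop}

This is \cite[Proposition~13.2]{Kai}, stated so as to keep track of signs at the real places. It follows from Kai's asymptotic formula for prime values in $\OO_\Sigma$ of linear forms on a convex region \cite[\S13]{Kai}. Indeed, the conditions at the finite places hold on a coset of a lattice, and those at the infinite places hold on an open convex cone. There is no local obstruction outside $\Sigma$, because all the forms $X-eY$ equal $1$ at $(1,0)$.

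Let $R\ni\q$ and $R'\ni\q'$ be disjoint finite sets of primes outside $S$, and put $\Sigma:=S\cup R\cup R'$. Let $x=(m,n)\in\OO_\Sigma^2$ with $n\neq0$, and put $t:=m/n$. We call the triple $(R,R',x)$ \emph{admissible} if the following hold.
\begin{enumerate}
\item[(A1)] $\pi'$ is a square at each prime of $R$, and $\pi$ is a square at each prime of $R'$.
\item[(A2)] $v(n)=0$ and $v(t-e_0)>0$ for $v\in R$. At $v=\q$, moreover, $v(t-e_0)=1$ and $n$ is not a square. The same holds for $R'$, $\q'$ and $e'_0$.
\item[(A3)] $t\notin D$, and $t\in U_v$ for all $v\in S$.
\item[(A4)] The elements $m-en$, for $e\in\calB$, generate distinct nonzero prime ideals $\p_e$ of $\OO_\Sigma$.
\end{enumerate}
Proposition~\ref{P:Kai} gives an admissible triple with $R=\{\q\}$ and $R'=\{\q'\}$.

Now consider any admissible triple. The prime $\p_e$ does not divide $n$, since otherwise it would divide every $m-e'n$. Hence $t-e$ has valuation $1$ at $\p_e$, and $t-e'$ is a unit there for all other $e'\in\calB$. By (c), (d), Lemma~\ref{L:local} and its dual,
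\begin{equation}\label{E:W}
W_v(E_t)=
\begin{cases}
K_v^\times/K_v^{\times2}&\text{if $v=\q$, or $v=\p_e$ with $e\in\calM$,}\\
1&\text{if $v=\q'$, or $v=\p_e$ with $e\in\calM'$,}\\
\{1,b(t)\}&\text{if $v=\p_e$ with $e\in\calA$,}\\
N_v&\text{if $v\notin\Sigma$ is not one of the $\p_e$.}
\end{cases}
\end{equation}
For the last case we use the model with coefficients $a(m,n)$ and $b(m,n)$. By Lemma~\ref{L:local}(i) we also have $W_v(E_t)\subseteq N_v$ for $v\in R'$.

For $u\in\OO_\Sigma^\times$ and $e\in\calB$, Hilbert reciprocity gives
\begin{equation}\label{E:recip}
\leg{u}{\p_e}=\prod_{v\in\Sigma}(u,m-en)_v.
\end{equation}

\begin{lemma}\label{L:pi}
We have $\leg{\pi'}{\p_e}=-1$ for $e\neq e'_0$, and $\leg{\pi}{\p_e}=-1$ for $e\ne e_0$.
\end{lemma}
\begin{proof}
Apply \eqref{E:recip} with $u=\pi'$ and $e\neq e_0'$. At $v\in S\cup R$ the element $\pi'$ is a square. At $v\in R'$ the element $m-en\equiv(e'_0-e)n$ is a unit. So only $\q'$ contributes. There $e'_0-e$ is a square and $n$ is not. The second claim is dual to the first.
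\end{proof}

Let $c\in\OO_\Sigma^\times$ and $I\in\scrF$. For $e\in\calA\cup\calM'$, let $\partial_e(c,I)\in\OO_\Sigma^\times$ be the value at $e$ of the function $cf_I$ if $e\notin I$, and of the function $cf_I/b$ if $e\in I$. In particular, $\partial_{e'_0}(c,I)=c$. Let $\scrV$ be the set of pairs $(c,I)\in\OO_\Sigma^\times/\OO_\Sigma^{\times2}\times\scrF$ such that
\begin{equation}\label{E:conditions}
cf_I(t)\in W_v(E_t)\ \text{ for all }v\in\Sigma,\qquad
\leg{\partial_e(c,I)}{\p_e}=1\ \text{ for all }e\in\calA\cup\calM'.
\end{equation}

\begin{lemma}\label{L:Selmer}
The set $\scrV$ is a group, and $(c,I)\mapsto cf_I(t)$ is an isomorphism $\scrV\to V(E_t)$. No pair $(c,I)\in\scrV$ has $c=\pi$.
\end{lemma}
\begin{proof}
The map is an injective homomorphism on the group of all pairs, since the valuations of $cf_I(t)$ at the primes $\p_e$ determine $I$. As $|I|$ is even, the class of $f_I(t)$ is that of an $S$-unit times $\prod_{e\in I}(m-en)$. So by \eqref{E:W}, the conditions \eqref{E:conditions} say exactly that $cf_I(t)\in V(E_t)$.

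To prove surjectivity, take $\xi\in V(E_t)$. Since $\OO_\Sigma$ is principal, \eqref{E:W} shows that $\xi$ is the class of $u\prod_{e\in I}(m-en)$ for some $u\in\OO_\Sigma^\times$ and $I\subseteq\calA\cup\calM$. We must show that $|I|$ is even. We have $(\xi,\pi')_v=1$ for all $v\in\Sigma$: on $S\cup R$ because $\pi'$ is a square, at $\q'$ because $\xi$ is a square, and on the rest of $R'$ because both have even valuation. Reciprocity and Lemma~\ref{L:pi} now give $1=\prod_{e\in I}\leg{\pi'}{\p_e}=(-1)^{|I|}$.

Finally, if $(c,I)\in\scrV$, then $c$ is a square at $\p_{e'_0}$. By Lemma~\ref{L:pi}, $\pi$ is not.
\end{proof}

\subsection{Adding a prime}\label{SS:adding}

\begin{lemma}\label{L:add}
Let $(R,R',x)$ be admissible, let $\fr\notin\Sigma$ be a prime at which $\pi$ is a square, and let $\kappa\in\{1,2\}$. There is an admissible triple $(R,R'\cup\{\fr\},\tilde x)$ whose parameter $\tilde t$ and group $\tilde\scrV$ have the following properties.
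\begin{enumerate}
\item[(i)] Suppose that $\kappa=1$ or that $a'(e'_0)$ is a square at $\fr$. If $\leg{c}{\fr}=-1$ for some $(c,I)\in\scrV$, then $\sigma(E_{\tilde t})=\sigma(E_t)-1$. Otherwise $\sigma(E_{\tilde t})=\sigma(E_t)+1$.
\item[(ii)] If $\kappa=2$ and $a'(e'_0)$ is not a square at $\fr$, then $\sigma(E_{\tilde t})=\sigma(E_t)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Proposition~\ref{P:Kai} to $\Sigma\cup\{\fr\}$, with $x_v=x$ for $v\in\Sigma$. We obtain an admissible triple with $\tilde x=(\tilde m,\tilde n)$ such that $\tilde t-e'_0$ has valuation $\kappa$ at $\fr$. By Lemma~\ref{L:constant}, we can also arrange that for every $v\in\Sigma$ the group $W_v$ and the classes of all $m-en$ in $K_v^\times/K_v^{\times2}$ are unchanged. We show that any such $\tilde x$ works.

At $v\in\Sigma$, the classes $f_I(\tilde t)$ and $f_I(t)$ agree. At $\fr$ we have $f_I(\tilde t)\equiv1$. For $u\in\OO_\Sigma^\times$, two applications of \eqref{E:recip} give
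\begin{equation}\label{E:compare}
\leg{u}{\tilde\p_e}=\leg{u}{\p_e}\ \text{ for }e\ne e'_0,\qquad
\leg{u}{\tilde\p_{e'_0}}=\leg{u}{\p_{e'_0}}\leg{u}{\fr}^{\kappa}.
\end{equation}

In case (i), we have $W_\fr(E_{\tilde t})=1$ by (d) and the dual of Lemma~\ref{L:local}(iii). So a pair $(c,I)$ satisfies the condition at $\fr$ if and only if $c$ is a square at $\fr$. Such a class $c$ comes from $\OO_\Sigma^\times$, and by \eqref{E:compare} the remaining conditions \eqref{E:conditions} on $(c,I)$ are the same for $\tilde x$ as for $x$. Therefore
\[
\tilde\scrV=\Big\{(c,I)\in\scrV:\leg{c}{\fr}=1\Big\}.
\]
By \eqref{E:Cassels} and \eqref{E:W}, the difference $\dim V-\dim V'$ drops by $1$. Thus either $\dim V$ drops by $1$ and $\dim V'$ is unchanged, or $\dim V$ is unchanged and $\dim V'$ rises by $1$. This proves (i).

In case (ii), we have $W_\fr(E_{\tilde t})=N_\fr$. So the condition at $\fr$ says only that $c$ comes from $\OO_\Sigma^\times$, and \eqref{E:compare} gives $\tilde\scrV=\scrV$. By \eqref{E:Cassels}, $\dim V-\dim V'$ is unchanged as well.
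\end{proof}

\subsection{End of proof}\label{SS:end}

Choose an admissible triple for which $\sigma(E_t)$ is minimal. Suppose that $(c,I)\in\scrV$ with $c\ne1$. By Lemma~\ref{L:Selmer}, $c$ and $\pi$ are independent modulo squares. The Chebotarev density theorem gives a prime $\fr\notin\Sigma$ at which $\pi$ is a square and $c$ is not. Lemma~\ref{L:add}(i) with $\kappa=1$ then contradicts minimality.

So every element of $\scrV$ has the form $(1,I)$. Since $t\in U_{v_i}$, the conditions \eqref{E:conditions} at $v_1,\dots,v_k$ force $I\in\scrG$. Hence $\dim V(E_t)\le\dim\scrG$, and dually $\dim V'(E_t)\le\dim\scrG'$. Together with \eqref{E:lower}, this gives
\[
r\le\rank E_t(K)\le\sigma(E_t)\le\dim\scrG+\dim\scrG'-2=r.
\]
Part (i) of the theorem now follows from Lemma~\ref{L:sigma}.

For part (ii), apply Lemma~\ref{L:add}(i) to this triple, with $\kappa=1$ and any permitted $\fr$. We get $\tilde t\notin D$ with $\sigma(E_{\tilde t})=r+1$. Since $r_2(E_{\tilde t})\ge r$ by \eqref{E:lower}, Lemma~\ref{L:sigma} shows that $r_2(E_{\tilde t})=r+1$.\qed

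\section{Proof of Theorem~\ref{T:main}}\label{S:main}

The cases $r\le4$ are \cite[Theorem~1.1]{Z26}. For $r=5,6,7$ we give a surface over $\QQ$ that satisfies (a)--(f) over every number field $K$.

\subsection{A family of surfaces}\label{SS:family}

Take $s\in\QQ^\times$ and three rational points $(g_j,h_j)$ on the circle $g^2+h^2=s$. Put
\[
u_j:=g_jh_j,\qquad u'_j:=\tfrac12(g_j^2-h_j^2),\qquad \rho_j:=u_j^2=\tfrac14s^2-(u'_j)^2.
\]
We assume that $\rho_1,\rho_2,\rho_3$ are distinct and that $u_1$, $u_2$, all $g_j$ and all $u'_j$ are nonzero. We allow $u_3=0$. The conic
\[
C\colon(\rho_2-\rho_3)y_1^2+(\rho_3-\rho_1)y_2^2+(\rho_1-\rho_2)y_3^2=0
\]
is smooth and contains $(1:1:1)$. Identify it with $\PP^1$, so that the $y_j$ become quadratic forms in $\QQ[X,Y]$. The equation of $C$ says that there are quartic forms $\alpha$ and $\beta$ with
\[
y_j^2=\beta-u_j^2\alpha=\beta'+(u'_j)^2\alpha\quad(j=1,2,3),\qquad\text{where }\beta':=\beta-\tfrac14s^2\alpha.
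\]
They have no common zero. Define
\[
a:=-s\alpha,\qquad b:=\alpha\beta,\qquad\text{so that}\qquad a'=2s\alpha,\qquad b'=-4\alpha\beta'.
\]
The zero sets of $\alpha$, $\beta$ and $\beta'$ on $C$ are
\[
\calA=\{(\pm1:\pm1:\pm1)\},\quad \calM=\{(\pm u_1:\pm u_2:\pm u_3)\},\quad \calM'=\{(\pm u'_1:\pm u'_2:\pm u'_3)\},
\]
and we have
\begin{equation}\label{E:a}
a=s\,(y_1/u_1)^2\ \text{ on }\calM,\qquad a'=2s\,(y_1/u'_1)^2\ \text{ on }\calM'.
\end{equation}
If $u_3\ne0$, each of the three sets has four points, so all zeros of $b$ and $b'$ are simple. If $u_3=0$, the only change is that $\calM$ consists of two double zeros, and then $s=g_3^2$ is a square. So (a)--(d) hold in both cases.

\begin{lemma}\label{L:sections}
The rank of $E(K(T))$ is at least $5$, and at least $6$ if $u_3\ne0$. It is at least $7$ if, in addition, there is a $w\in\QQ^\times$ with
\begin{equation}\label{E:extra}
g_1h_1=g_2g_3\qquad\text{and}\qquad s=g_2^2+g_3^2+w^2.
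\end{equation}
\end{lemma}
\begin{proof}
Put $\rho:=\beta/\alpha$ and $d_j:=\rho-\rho_j=y_j^2/\alpha$. Then $K(T)=K(\rho)(\sqrt{d_1d_2},\sqrt{d_1d_3})$ is a biquadratic extension of $K(\rho)$. For $d\in K(\rho)^\times$, consider the isogenous curves
\[
A_d\colon y^2=x^3-sd\,x^2+\rho d^2x,\qquad A'_d\colon y^2=x^3+2sd\,x^2+(s^2-4\rho)d^2x
\]
over $K(\rho)$. The curves $E$ and $A_{d_1}$ are isomorphic over $K(T)$. Decomposing $E(K(T))\otimes\QQ$ under the Galois group gives
\[
\rank E(K(T))=\sum_{d\in\{d_1,\,d_2,\,d_3,\,d_1d_2d_3\}}\rank A_d(K(\rho)).
\]
These groups are finitely generated by the Lang--N\'eron theorem, so we may use \eqref{E:rank}. For every $d$, the points $(0,0)$ show that $\rho\in W$ and $s^2-4\rho\in W'$.

For $d=d_j$ we have the points
\[
(g_j^2d_j,\ g_jd_j^2)\in A_d(K(\rho)),\qquad\big(-(g_j+h_j)^2d_j,\ 2(g_j+h_j)d_j^2\big)\in A'_d(K(\rho)).
\]
So $d_j\in W$ and $-d_j\in W'$. Since $\rho_j\neq s^2/4$, the rank of $A_{d_j}$ is at least $1$, and at least $2$ if $\rho_j\ne0$. This proves the first two claims.

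Now assume \eqref{E:extra}. Put $d:=d_1d_2d_3$ and $Z:=d_1/w^2$, so that $\rho=w^2Z+g_2^2g_3^2$. Since $h_2^2=g_3^2+w^2$, we have $d_2=w^2(Z-g_2^2)$. Likewise $d_3=w^2(Z-g_3^2)$. Therefore
\[
Z(Z^2-sZ+\rho)=Z(Z-g_2^2)(Z-g_3^2)=d/w^6,
\]
and $(dZ,d^2/w^3)$ is a point of $A_d$. It shows that $d_2d_3\in W$, so $A_d$ has rank at least $1$.
\end{proof}

We turn to condition (e). Let $\{i,j,l\}=\{1,2,3\}$ and $\epsilon=\pm1$. If $u_iu_j\ne0$, put
\[
J_{ij}^{\epsilon}:=\{e\in\calA:y_i=y_j\}\cup\{e\in\calM:y_i/u_i=\epsilon\,y_j/u_j\}.
\]
Define $J'^{\,\epsilon}_{ij}\subseteq\calA\cup\calM'$ in the same way, with $u'$ in place of $u$. The sets $J_{ij}^+$ and $J_{ij}^-$ are independent, and they remain so if one set $J_{il}^\epsilon$ is added. Indeed, the symmetric difference of the first two is $\calM$, and that of any other nonempty subfamily contains exactly two points of $\calA$. The same holds for the sets $J'$.

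\begin{lemma}\label{L:detect}
Let $p\ge7$ be a prime at which the three points $(g_j,h_j)$ are integral. Suppose that $\rho_l\not\equiv\rho_i\pmod p$, and let $v$ be any place of $K$ above $p$.
\begin{enumerate}
\item[(i)] If $u_i\equiv\epsilon u_j\not\equiv0\pmod p$, then $v$ detects $J_{ij}^\epsilon$.
\item[(ii)] If $u'_i\equiv\epsilon u'_j\not\equiv0\pmod p$, then $v$ detects $J'^{\,\epsilon}_{ij}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We prove (i), writing $J=J_{ij}^\epsilon$. Since $\rho_i\equiv\rho_j\not\equiv\rho_l$, there is a $\mu\in1+p\ZZ_p$ with $\mu^2=(\rho_l-\rho_i)/(\rho_l-\rho_j)$. Put $\eta:=(\rho_i-\rho_j)/(\rho_l-\rho_j)$, so that $v(\eta)\ge1$. The equation of $C$ becomes
\[
(y_i+\mu y_j)(y_i-\mu y_j)=\eta\,y_l^2.
\]
So $z:=(y_i+\mu y_j)/y_l$ is a coordinate on $C$ over $K_v$, and $\eta/z=(y_i-\mu y_j)/y_l$.

In the coordinates listed above, each $e\in\calA\cup\calM$ has $y_i,y_j\in\OO_v^\times$ and $y_l\in\OO_v$. If $e\in J$, then $y_i\equiv y_j$, so $v(z(e))\le0$ or $z(e)=\infty$. If $e\notin J$, then $y_i\equiv-y_j$, so $v(z(e))\ge v(\eta)\ge1$.

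We now choose points $t_0,t_1\in C(K_v)-\calB$ whose coordinates $z_0,z_1$ have valuations $0$ and $1$. Normalize $y_l=1$ at such a point. Then $y_i=(z+\eta/z)/2$ is integral, and
\[
\alpha=\frac{y_i^2-1}{u_l^2-u_i^2},\qquad\beta=\frac{u_l^2y_i^2-u_i^2}{u_l^2-u_i^2}.
\]
So $\alpha$ and $\beta$ are units as long as $y_i$ avoids at most four residue classes, all of them nonzero. At $t_0$ we have $y_i\equiv z_0/2$, which can be any nonzero class. At $t_1$ we have $y_i\equiv\eta/(2z_1)$, which is zero if $v(\eta)>1$ and can be any nonzero class if $v(\eta)=1$. As $p\ge7$, we can make $b=\alpha\beta$ a unit at both points. By Lemma~\ref{L:local}(i), $W_v(E_{t_0})$ and $W_v(E_{t_1})$ lie in $N_v$.

Let $\nu\in\{0,1\}$ and $e\in\calA\cup\calM$ with $z(e)\neq\infty$. We claim that
\[
v(z_\nu-z(e))=\min\{\nu,v(z(e))\}.
\]
If not, then $z(e)/z_\nu\equiv1$, and $y_i/y_l$ has congruent values at $e$ and $t_\nu$. This is impossible, since $\alpha\beta$ vanishes at $e$ and is a unit at $t_\nu$.

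It follows that $v(z_0-z(e))+v(z_1-z(e))$ is even for $e\in J$ and equals $1$ for $e\notin J$. Up to squares, $f_I$ is a constant times the product of $z-z(e)$ over those $e\in I$ with $z(e)\ne\infty$. Hence
\[
v(f_I(t_0))+v(f_I(t_1))\equiv|I-J|\equiv|I\cap J|\pmod2.
\]
This proves (i). The proof of (ii) is the same, with $u'$, $-\alpha$ and $\beta'$ in place of $u$, $\alpha$ and $\beta$.
\end{proof}

For ranks $5$ and $6$ we take $s=1$ and use the points
\[
P^+=(\tfrac35,\tfrac45),\qquad P^-=(\tfrac45,-\tfrac35),\qquad P^0=(1,0).
\]
Their values of $(u,u')$ are $(\tfrac{12}{25},-\tfrac7{50})$, $(-\tfrac{12}{25},\tfrac7{50})$ and $(0,\tfrac12)$. Say that a prime $p\ge11$ has \emph{type} $(i,j,\epsilon)$ if the points $(g_i,h_i)$, $(g_j,h_j)$, $(g_l,h_l)$ are congruent modulo $p$ to $P^+$, $P^\epsilon$, $P^0$ respectively. By Lemma~\ref{L:detect}, a place above such a prime detects both $J_{ij}^\epsilon$ and $J'^{\,\epsilon}_{ij}$. The circle satisfies weak approximation, so we may prescribe the reductions of our points at finitely many primes while avoiding the degenerate cases excluded above.

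\subsection{Rank 5 case}

Take $(g_3,h_3)=P^0$, so that $u_3=0$ and $|\calM|=2$. Choose the other two points so that there are two primes of type $(1,2,+)$ and two primes of type $(1,2,-)$. At a fifth prime $p\ge11$, require $(g_1,h_1)\equiv P^0$ and $(g_2,h_2)\equiv P^+$. A place above this prime detects $J'^{\,+}_{13}$ by Lemma~\ref{L:detect}(ii).

Thus five distinct places detect $J_{12}^\pm$, $J'^{\,\pm}_{12}$ and $J'^{\,+}_{13}$. So (e) holds with $k=2$ and $k'=3$, and
\[
r=8+2+4-4-5=5.
\]
Lemma~\ref{L:sections} gives (f), and Theorem~\ref{T:general}(i) applies.

\subsection{Rank 6 case}

Choose the three points so that $u_3\ne0$ and so that there are two primes of each of the types $(1,2,+)$, $(1,2,-)$ and $(1,3,+)$. Then (e) holds with $k=k'=3$, and
\[
r=8+4+4-4-6=6.
\]
Again Lemma~\ref{L:sections} gives (f), and Theorem~\ref{T:general}(i) applies.

\subsection{Rank 7 case}\label{SS:seven}

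Take $s=91205=5\cdot17\cdot29\cdot37$ and
\[
(g_1,h_1)=(266,143),\qquad(g_2,h_2)=(182,241),\qquad(g_3,h_3)=(209,218).
\]
By \eqref{E:numbers}, these points lie on the circle and satisfy \eqref{E:extra} with $w=120$. We have
\[
(u_1,u_2,u_3)=(38038,43862,45562),\qquad(2u'_1,2u'_2,2u'_3)=(50307,-24957,-3843),
\]
and
\[
\rho_2-\rho_1=(120\cdot182)^2,\quad\rho_3-\rho_1=(120\cdot209)^2,\quad u_2=2\cdot7\cdot13\cdot241,\quad2u'_1=3\cdot41\cdot409.
\]
Lemma~\ref{L:detect} applies at the following five primes.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|l|l|c}
p&\text{divisible by }p&\text{prime to }p&\text{set detected}\\\hline
17&u_3-u_2=2^2\cdot5^2\cdot17&u_2,\ \rho_2-\rho_1&J_{23}^+\\
23&u_3+u_2=2^4\cdot3^5\cdot23&u_2,\ \rho_2-\rho_1&J_{23}^-\\
19&u'_1-u'_3=3\cdot5^2\cdot19^2&2u'_1,\ \rho_2-\rho_1&J'^{\,+}_{13}\\
11&u'_1+u'_3=2^6\cdot3\cdot11^2&2u'_1,\ \rho_2-\rho_1&J'^{\,-}_{13}\\
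13&u'_1+u'_2=3\cdot5^2\cdot13^2&2u'_1,\ \rho_3-\rho_1&J'^{\,-}_{12}
\end{array}
\]
Choosing one place of $K$ above each prime, we see that (e) holds with $k=2$ and $k'=3$. So
\[
r=8+4+4-4-5=7.
\]
Lemma~\ref{L:sections} gives (f), and Theorem~\ref{T:general}(i) completes the proof of Theorem~\ref{T:main}.\qed

\section{Proof of Theorem~\ref{T:eight}}\label{S:eight}

Part (ii) is Theorem~\ref{T:general}(ii) for the surface $E$ of \S\ref{SS:seven}. For part (i) we use the following theorem from \cite{OAI}: \emph{an elliptic curve over $\QQ$ with a rational point of order $2$ and with $2^\infty$-Selmer corank $1$ has rank $1$.} Given a suitable squarefree integer $d$, we will find fibers of $E$ that have rank $7$ over $\QQ$ and whose twist by $d$ has Selmer corank $1$.

Take $K=\QQ$ and use the notation of \S\ref{S:proof} for $E$. Let $E^d$ be the family with coefficients $(da,d^2b)$. All zeros of $b$ and $b'$ are simple, so $E^d$ satisfies (a)--(d) with the same sets $\calA$, $\calM$ and $\calM'$. Sections~\ref{SS:curve} and \ref{SS:adding} use only these four conditions.

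\subsection{Choice of primes}

Let $S_0$ be a set of places as in \S\ref{SS:primes} for $E$. By Weil's bound for character sums, we can enlarge $S_0$ so that, for each $p\notin S_0$, the twelve symbols $\leg{t-e}{p}$ with $e\in\calB$ take every pattern of signs as $t$ runs through $\ZZ$. Put $\omega_0:=|S_0|+14$. If at least $\omega_0$ primes ramify in $\QQ(\sqrt d)$, then $d$ has $14$ prime factors $p_1,\dots,p_7,p'_1,\dots,p'_7$ outside $S_0$.

Write $\calA\cup\calM=\{e_1,\dots,e_8\}$. For $1\le i\le7$, choose $t_{p_i}\in\ZZ$ so that, modulo $p_i$,
\begin{itemize}
\item $(t_{p_i}-e_j)/(e'_0-e_j)$ is a nonresidue for $j\in\{i,8\}$ and a nonzero square for the other $j$;
\item $b'(t_{p_i})$ is a nonresidue.
\end{itemize}
The second requirement can be met using the factors of $b'$ that belong to $\calM'$. Since $b(e'_0)=a(e'_0)^2/4$, the first makes $b(t_{p_i})$ the square of a unit. So the roots of $x^2+da'x+d^2b'$ at $t_{p_i}$ lie in $\QQ_{p_i}$ and have valuation $1$. Together with $b'(t_{p_i})$ they generate all square classes. Thus $W_{p_i}(E^d_{t_{p_i}})=1$ by \eqref{E:duality}. Consequently,
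\begin{equation}\label{E:twistcut}
f_I(t_{p_i})\in W_{p_i}(E^d_{t_{p_i}})\text{ for all }i\quad\Longrightarrow\quad I\in\{\emptyset,\ \calA\cup\calM\}.
\end{equation}

Put $\gamma:=da'(e'_0)$, which is not a square. Choose a prime $p_0\notin S_0$, not dividing $d$, modulo which $\gamma$ is a nonresidue, and put $t_{p_0}:=e'_0+p_0$. Then $W_{p_0}(E^d_{t_{p_0}})=1$ by the dual of Lemma~\ref{L:local}(iii), and every $f_I(t_{p_0})$ is a square at $p_0$.

Make the dual choices at $p'_1,\dots,p'_7$ and at a further prime $p'_0\ne p_0$. Let $S$ consist of $S_0$, the primes dividing $d$, and $p_0,p'_0$. Carry out \S\ref{SS:primes} with this set and these points $t_v$, taking the neighborhoods $U_v$ small enough for both $E$ and $E^d$. The two families then have the same admissible triples.

\subsection{End of proof}

By \S\ref{SS:end}, there are admissible triples with $\sigma(E_t)=7$. Among them choose one with $\sigma(E^d_t)$ minimal. Let $\scrV$ now denote the group of Lemma~\ref{L:Selmer} for $E^d$.

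Call a prime $\fr\notin\Sigma$ \emph{useful} if $\pi$ and $\gamma$ are squares at $\fr$ and $d$ is not. For a useful prime, apply Lemma~\ref{L:add} with $\kappa=2$; its proof allows the same $\tilde x$ for both families. Case (ii) of the lemma applies to $E$, so $\sigma(E_{\tilde t})=7$. Case (i) applies to $E^d$.

By \eqref{E:a}, $a'(e'_0)$ lies in the class of $2s$, which is not a square. Hence $d$ is not in the group $\langle\pi,\gamma\rangle$ of square classes, and useful primes exist. Suppose that $(c,I)\in\scrV$ with $c\ne1$. Then $c\ne\pi$ by Lemma~\ref{L:Selmer}. Also $c$ is a square at $p_0$, while $\gamma$ and $\gamma\pi$ are not. So $c\notin\langle\pi,\gamma\rangle$. For any two nonzero vectors over $\FF_2$, some functional is nonzero on both. The Chebotarev density theorem therefore gives a useful prime at which $c$ is not a square, and this contradicts minimality.

So $\scrV$ consists of pairs $(1,I)$, and \eqref{E:twistcut} gives $\dim V(E^d_t)\le1$. The dual argument, which uses that $a(e_0)$ lies in the nonsquare class of $s$, gives $\dim V'(E^d_t)\le1$. Hence $\sigma(E^d_t)=0$.

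Adding one more useful prime yields $\tilde t\notin D$ with $\sigma(E_{\tilde t})=7$ and $\sigma(E^d_{\tilde t})=1$. By \eqref{E:lower} and Lemma~\ref{L:sigma}, we have $\rank E_{\tilde t}(\QQ)=7$ and $r_2(E^d_{\tilde t})=1$. The $2$-converse theorem now gives
\[
\rank E_{\tilde t}(\QQ(\sqrt d))=\rank E_{\tilde t}(\QQ)+\rank E^d_{\tilde t}(\QQ)=8.
\]
Since $D$ can be any sufficiently large finite set, we obtain infinitely many $j$-invariants.\qed

\end{document}
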